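\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{\textbf{Global BV solutions and uniform time asymptotics of partially dissipative hyperbolic systems}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider one-dimensional strictly hyperbolic systems of balance laws with genuinely nonlinear or linearly degenerate fields, a dissipative convex entropy and the Shizuta--Kawashima condition. When the equilibrium speeds are simple, we construct global entropy solutions for all data that are small in $BV\cap L^2$, and prove that $\TV U(t)\lesssim \TV U_0+\|U_0\|_{L^2}^2$. The data need not be integrable, and their mass is unrestricted. For data that are small in $BV\cap L^1$, the equilibrium speeds may be multiple, the total variation decays like $(1+t)^{-1/2}$, and the flow is Lipschitz in $L^1$ uniformly in time. The proof treats the low frequencies by parabolic $L^1$ estimates on effective unknowns, and the high frequencies by the Glimm functional of an extended system.
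\end{abstract}

\noindent\textbf{AMS Subject Classification:} 35L65; 35L60; 35L67; 35B40

\section{Introduction}
\subsection{Presentation of the model}
In flows with friction, viscoelastic materials and moment closures of kinetic equations, some unknowns are conserved while the others are driven toward equilibrium. The foundations of the mathematical theory of such relaxation were laid by Liu \cite{Liu} and by Chen, Levermore \& Liu \cite{CLL}. Relaxation damps waves without smoothing them, so steep data of small amplitude can produce shocks.

We study the Cauchy problem
\begin{equation}\label{sys}
\partial_tU+\partial_xF(U)=G(U),\qquad U|_{t=0}=U_0,
\end{equation}
where $x\in\R$, $U\in\R^n$, and $F,G$ are smooth near $0$ with $F(0)=G(0)=0$. Put $A=F'(0)$, $B=G'(0)$ and $m=\dim\Ker B$. The following hypotheses are standard.
\begin{itemize}
\item[(H1)] $A$ has real eigenvalues $\lambda_1<\dots<\lambda_n$. Near $0$, each characteristic field is genuinely nonlinear or linearly degenerate.
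\item[(H2)] $G$ takes its values in $\Ran B$, so that \eqref{sys} contains $m$ conservation laws. There is a smooth entropy pair $(\eta,\psi)$ with $\eta(0)=0$, $\eta'(0)=0$, $\eta''(0)>0$ and $\eta'(U)G(U)\le-c|G(U)|^2$.
\item[(H3)] (Shizuta--Kawashima \cite{SK}) No eigenvector of $A$ lies in $\Ker B$.
\end{itemize}
Let $P$ be the projection onto $\Ker B$ that is orthogonal for $\eta''(0)$. In our first theorem, the equilibrium system is also strictly hyperbolic:
\begin{itemize}
\item[(H4)] The restriction of $PA$ to $\Ker B$ has simple eigenvalues.
\end{itemize}
This is automatic if $m\le1$. An example with $m=2$ is viscoelasticity with stress relaxation,
\[
u_t-v_x=0,\qquad v_t-(f(u)-w)_x=0,\qquad w_t=g(u)-w,
\]
where $f(0)=g(0)=0$, $0<g'<f'$ and $f''\ne0$. Its entropy is $\frac12v^2+\int_0^uf-uw+\int_0^wg^{-1}$.

Classical solutions are well understood. Hanouzet and Natalini \cite{HN} and Yong \cite{Yong} proved global existence for small Sobolev data, and Bianchini, Hanouzet \& Natalini \cite{BHN} described the asymptotics. Xu and Kawashima \cite{XK} and Crin-Barat and Danchin \cite{CD} reached critical Besov spaces. All these results require a small gradient. For weak entropy solutions, assumed to exist, Ruggeri and Serre \cite{RS} proved $L^2$ decay when the conserved quantities have zero mass.

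Less is known about the existence of $BV$ solutions. Dafermos and Hsiao \cite{DH} constructed them when $B$ is strictly diagonally dominant in a basis of eigenvectors of $A$; see also \cite{AG,Chr}. This forces $m=0$. For $m\ge1$, Dafermos introduced a nonlocal redistribution of the damping. He obtained global existence \emph{assuming} that the equilibrium is $L^1$-stable \cite{D13}. For general systems, he verified that assumption for data with small $\int(1+x^2)|U_0|^2dx$ and zero mass, $\int PU_0\,dx=0$; see \cite{D15} and \cite[Chapter XVI]{Dbook}. Other data have been treated for systems with additional structure, such as the damped $p$-system \cite{D95,DP}, a $2\times2$ chemotaxis model \cite{CZ}, and the semilinear Jin--Xin model \cite{Bia}.

As far as we know, global existence in $BV$ under (H1)--(H3) has remained open for general systems, even for small compactly supported data of nonzero mass. We prove it here. Under (H4), we also remove the integrability assumption.

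\subsection{Main results}
An \emph{admissible solution} is a weak solution of small amplitude, bounded in $BV$ and Lipschitz in time with values in $L^1_{\rm loc}$, such that for all $\tau,y$ and $R$,
\begin{equation}\label{adm}
\lim_{s\downarrow0}\frac1s\int_{|x|\le Rs}\big|U(\tau+s,y+x)-U^\sharp(x/s)\big|\,dx=0 .
\end{equation}
Here $U^\sharp$ is the Lax solution of the Riemann problem for $U_t+F(U)_x=0$ with states $U(\tau,y\pm)$. Such solutions satisfy the entropy inequality (see Section \ref{s2}).

\begin{Thm}\label{T1}
Assume {\rm(H1)--(H4)}. There exist $c_0,C>0$ such that, if $U_0\in BV\cap L^2$ and
\[
\cE_0\triangleq\TV U_0+\|U_0\|_{L^2}^2\le c_0,
\]
then \eqref{sys} has a global admissible solution, and for all $t\ge0$,
\begin{equation}\label{main}
\TV U(t)\le C\cE_0,\qquad \|U(t)\|_{L^2}^2+\int_0^t\|G(U)\|_{L^2}^2\,ds\le C\|U_0\|_{L^2}^2 .
\end{equation}
If also $U_0\in L^1$, with any norm, then $U\in{\rm Lip}_{\rm loc}(\R^+;L^1)$, and it is the only admissible solution of small variation in that space.
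\end{Thm}

The second result does not use (H4).

\begin{Thm}\label{T2}
Assume {\rm(H1)--(H3)}. There exist $c_1,C>0$ such that, if
\[
\cX_0\triangleq\TV U_0+\|U_0\|_{L^1}\le c_1,
\]
then \eqref{sys} has a global admissible solution, unique in the same class, and
\begin{equation}\label{decay}
\|U(t)\|_{L^1}+(1+t)^{\frac12}\big(\TV U(t)+\|G(U(t))\|_{L^1}\big)\le C\cX_0 .
\end{equation}
Any two such solutions $U,\widetilde U$ satisfy, for all $t\ge0$,
\begin{equation}\label{lip}
\|U(t)-\widetilde U(t)\|_{L^1}\le C\|U_0-\widetilde U_0\|_{L^1}.
\end{equation}
\end{Thm}

\subsection{Comments on the main results}
\begin{itemize}
\item[1.] Theorem \ref{T1} is a counterpart, with shocks, of the theorems of \cite{HN,Yong}. Since $\|U_0\|_{L^2}^2\le\|U_0\|_{L^1}\TV U_0$, it allows arbitrarily large masses. It also covers tails like $|x|^{-a}$ for every $a>1/2$.
\item[2.] In Theorem \ref{T2}, the $L^1$-stability of the equilibrium is a conclusion, and it needs neither weights nor zero mass. Interpolation gives the heat kernel rates $\|U(t)\|_{L^r}\lesssim(1+t)^{-\frac12(1-\frac1r)}$ for $1\le r\le\infty$.
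\item[3.] For a stiff source $G/\varepsilon$, rescaling gives $\TV U(t)\le C(\TV U_0+\varepsilon^{-1}\|U_0\|_{L^2}^2)$ whenever the bracket is small. We do not obtain a bound uniform in $\varepsilon$ for fixed data. Distinct states at $\pm\infty$ and fields violating (H1) are not treated either.
\end{itemize}

\subsection{Strategies of proofs}
\subsubsection{Spectral behavior of the solution}
For small $\xi$, the matrix $B-i\xi A$ has $m$ eigenvalues of convection--diffusion type, and the others are damped. For large $\xi$, its eigenvalues are $-i\lambda_i\xi+B_{ii}+O(|\xi|^{-1})$, where $B_{ii}<0$ are the diagonal entries of $B$ in an eigenbasis of $A$. The off-diagonal entries, which obstruct the theory of \cite{DH}, therefore matter only at bounded frequencies.

We exploit this by the method that Crin-Barat, Shou \& Zhang \cite{CSZ} applied to the Jin--Xin model, following \cite{CD}. The two regimes are measured in different spaces, the low frequencies are decoupled by effective unknowns, and thresholds are placed so that the coupling terms can be absorbed. In \cite{CSZ} the spaces are built on $L^p$ and $L^2$. Here we take $p=1$ at low frequencies and use the Glimm functional at high frequencies.

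\subsubsection{Effective unknowns}
At low frequencies, the entropy controls in $L^1_{t,x}$ every product of two derivatives of $U^\ell$, the low-frequency part of $U$. We can therefore diagonalize the equation for $\partial_xU^\ell$ as if its coefficients were constant. The resulting unknowns solve scalar parabolic equations. Their third-order errors are controlled by an $L^1$ smoothing estimate that holds with any Lipschitz drift.

At high frequencies we use $U+N(1+\partial_x)^{-1}U$, a localized form of Dafermos' redistributed variable. By treating $(1+\partial_x)^{-1}U$ as an independent unknown, we obtain an autonomous system with a diagonally dominant source and a smoothing perturbation. The fractional step estimates of \cite{DH,AG,CG1} adapt to it.

\subsubsection{Large-time asymptotics}
For small $L^1$ data, the low frequencies are estimated by the Green function, as in \cite{BHN}. The high-frequency estimate, which also holds for differences, then transfers decay and stability to the whole solution.

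\subsection{Outline of the paper}
Section \ref{s2} fixes the notation. Theorem \ref{T1} is proved in Section \ref{s3} and Theorem \ref{T2} in Section \ref{s4}. The appendix states the quoted results on conservation laws and proves the linear lemmas.

\section{Preliminaries}\label{s2}
\noindent\textbf{Notations.} The constants in $\lesssim$ depend only on the system and on parameters already fixed. We write $\la t\ra=1+t$ and $\|\cdot\|_r=\|\cdot\|_{L^r(\R)}$. For a measure, $\|\cdot\|_1$ is the total mass. We set $F_2(U)=F(U)-AU$ and $G_2(U)=G(U)-BU$.

For the scalar product $\eta''(0)$, the matrix $A$ is symmetric and $\la BU,U\ra\le-c|BU|^2$. Replacing $U$ by $U+sU'$ with $U'\in\Ker B$ shows that $\Ker B\perp\Ran B$. Thus $Q=I-P$ projects onto $\Ran B$, and $B_0=B|_{\Ran B}$ satisfies $\la B_0v,v\ra\le-c|v|^2$ for some $c>0$. By (H3), in any eigenbasis of $A$,
\begin{equation}\label{diagpos}
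B_{ii}<0\quad\text{and}\quad Q_{ii}>0 .
\end{equation}
Near $0$, the set $\mathcal M=\{G=0\}$ is a smooth graph over $\Ker B$. The projection $\pi$ onto $\mathcal M$ along $\Ran B$ satisfies $|U-\pi(U)|\lesssim|G(U)|$.

Let $\chi$ be smooth, even, equal to $1$ on $[-\frac34,\frac34]$ and supported in $[-\frac43,\frac43]$. Let $f^\ell$ and $\Delta_jf$ be given by the multipliers
\[
\chi(2^{-J}\xi)\qquad\text{and}\qquad \mathbf 1_{\xi>0}\big(\chi(2^{-j-1}\xi)-\chi(2^{-j}\xi)\big).
\]
The threshold $J$ is fixed in Proposition \ref{high}. Our blocks contain only \emph{positive} frequencies. For real $f\in L^1$ and $k\geq1$, one has $\partial_x^kf^\ell=2\,{\rm Re}\sum_{j\le J}\partial_x^k\Delta_jf^\ell$. Writing the commutators as integrals gives, for any coefficient $a$,
\begin{equation}\label{comm}
2^j\|[\Delta_j,a]f\|_1+\|[\Delta_j,a]f_x\|_1+\|\partial_x[\Delta_j,a]f\|_1\lesssim\|a_x\|_2\|f\|_2 .
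\end{equation}

Let $\cK=(1+\partial_x)^{-1}$ be the convolution with $e^{-x}\mathbf 1_{x>0}$, so that $\partial_x\cK=I-\cK$. Its kernel is in $BV$. Hence, with $C$ independent of $J$,
\begin{equation}\label{split}
\|f-f^\ell\|_1\le C2^{-J}\TV f,\qquad \|\cK\mu\|_1\le\|\mu^\ell\|_1+C2^{-J}\|\mu\|_1 .
\end{equation}
We also use the seminorm $[f]=\|\cK f_x\|_2$. By Plancherel's theorem,
\begin{equation}\label{semi}
[f]^2=\frac14\int e^{-|y|}\|f(\cdot+y)-f\|_2^2\,dy,\qquad \|f(\cdot+y)-f\|_2\lesssim(1+|y|)[f].
\end{equation}

Finally, an admissible solution is locally $BV$ in $(t,x)$. By Vol'pert's chain rule, the measure $\eta(U)_t+\psi(U)_x-\eta'(U)G(U)$ is carried by its jumps. By \eqref{adm}, these are weak Lax shocks or contact discontinuities, so the measure is nonpositive (see \cite[Chapters I and VIII]{Dbook}). If $U\in{\rm Lip}([0,T];L^1)$, it follows that
\begin{equation}\label{energy}
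\|U(t)\|_2^2+\int_0^t\|G(U)\|_2^2\,ds\lesssim\|U_0\|_2^2 .
\end{equation}

\section{Uniform a priori estimates and global well-posedness}\label{s3}

\subsection{Low-frequency analysis}
\begin{Prop}\label{low}
Assume {\rm(H1)--(H4)} and fix $J$. There is $\delta>0$ such that every admissible solution $U\in{\rm Lip}([0,T];L^1)$ with $\|U\|_{L^\infty}\le\delta$ satisfies
\[
\sup_{t\le T}\|\partial_xU^\ell(t)\|_1\lesssim\cE_0,
\]
with a constant independent of $T$ and of $\|U_0\|_1$.
\end{Prop}

\begin{proof}
\underline{Step 1: Dissipation.} Set $\cD(t)=[U]^2+\|G(U)\|_2^2$. We first prove
\begin{equation}\label{diss}
\int_0^T\cD\,dt\lesssim\|U_0\|_2^2
\end{equation}
by Kawashima's compensation argument. In an orthonormal eigenbasis of $A$, let $\mathcal J_{ik}=-Q_{ik}/(\lambda_i-\lambda_k)$ for $i\ne k$, and $\mathcal J_{ii}=0$. Then $\mathcal J$ is skew and $A\mathcal J-\mathcal JA=\diag(Q_{ii})-Q$. The function $\Psi=\cK U$ solves $\Psi_t+A\Psi_x=\cK G(U)-\cK\partial_xF_2(U)$. By \eqref{diagpos},
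\[
\frac{d}{dt}\int\la\mathcal J\Psi_x,\Psi\ra\,dx=2\int\la\mathcal J\Psi_x,\Psi_t\ra\,dx
\le-c[U]^2+[QU]^2+C[U]\big(\|G(U)\|_2+[F_2(U)]\big).
\]
By \eqref{semi}, $[F_2(U)]+[G_2(U)]\lesssim\delta[U]$. Hence $[QU]\lesssim[BU]\lesssim\|G(U)\|_2+\delta[U]$. Since $|\int\la\mathcal J\Psi_x,\Psi\ra\,dx|\lesssim\|U\|_2^2$, \eqref{diss} follows from \eqref{energy} for small $\delta$.

\smallskip\noindent
\underline{Step 2: Effective unknowns.} Put $V=\partial_xU^\ell$ and $e=\pi(U^\ell)$. Then $\|e\|_\infty\lesssim\delta$, and \eqref{sys} and \eqref{semi} give, for each $k\ge0$,
\begin{equation}\label{L2}
\|\partial_x^kV\|_2+\|\partial_x^{k+1}e\|_2+\|e_t\|_2+\|U-U^\ell\|_2+\|U^\ell-e\|_2\lesssim\cD^{1/2}.
\end{equation}
Write $f\equiv g$ if $\|f-g\|_1\lesssim\cD(t)$. Let $\phi$ be the kernel of $f\mapsto f^\ell$. For a smooth function $f$, expand $f(U(x-y))$ around $U^\ell(x)$, as in \cite{CET}. For $k\ge1$ this gives
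\[
\big|\partial_x^k\big(f(U)^\ell\big)-f'(U^\ell)\partial_x^kU^\ell\big|(x)\lesssim\int|\phi^{(k)}(y)|\,|U(x-y)-U^\ell(x)|^2dy .
\]
By \eqref{semi} and \eqref{L2}, the right side is $\equiv0$, and $f'(U^\ell)$ may be replaced by $f'(e)$. Therefore
\begin{equation}\label{Veq}
\partial_t\partial_x^kV\equiv G'(e)\partial_x^kV-F'(e)\partial_x^{k+1}V,\qquad k\ge0 .
\end{equation}
Also by \eqref{L2}, any term in which a derivative falls on a coefficient of $\partial_x^kV$ is $\equiv0$.

By Lemma \ref{spec} and (H4), the matrix $G'(e)-\zeta F'(e)$ has $m$ eigenvalues
\[
-a_k(e)\zeta+b_k(e)\zeta^2+O(\zeta^3),\qquad b_k(0)>0,
\]
with smooth real left eigenvectors $l_k(e,\zeta)$. Let $L_k(e,\zeta)$ be the Taylor polynomial of $l_k$ of degree two in $\zeta$. Then
\[
L_k\big(G'(e)-\zeta F'(e)\big)=(-a_k\zeta+b_k\zeta^2)L_k+c_k(e)\zeta^3+d_k(e)\zeta^4
\]
for some smooth rows $c_k,d_k$. With the coefficients placed to the left of the derivatives, define
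\[
w_k=L_k(e,\partial_x)V\in\R,\qquad z=G'(e)V\in\Ran B .
\]
From \eqref{Veq} we obtain
\begin{align}
\partial_tw_k+\partial_x(a_kw_k)-\partial_x(b_k\partial_xw_k)&\equiv c_k\partial_x^3V+d_k\partial_x^4V,\label{weq}\\
\partial_tz-G'(e)z&\equiv-G'(e)F'(e)V_x .\label{zeq}
\end{align}
The map $V\mapsto\big((l_k(e,0)V)_k,\,G'(e)V\big)\in\R^m\times\Ran B$ is invertible for $e=0$, hence for small $e$. Thus, with smooth coefficients,
\begin{equation}\label{rec}
V=\sum_k r_k(e)w_k+M(e)z+M'(e)V_x+M''(e)V_{xx}.
\end{equation}

\noindent
\underline{Step 3: Dyadic estimates.} Let $y_j=\int_0^T\|\Delta_jV\|_1dt$, which is finite, and first take $j\le0$. By \eqref{weq}, \eqref{comm} and Bernstein's inequality, $W=\Delta_jw_k$ satisfies
\[
\big\|W_t+(a_kW)_x-b_k(0)W_{xx}\big\|_1\lesssim\delta2^{2j}\|W\|_1+2^{3j}\|\Delta_jV\|_1+\cD .
\]
Moreover $\|w_k(0)\|_1+\|z(0)\|_1\lesssim\TV U_0$. Lemma \ref{heat} and \eqref{diss} yield, for small $\delta$,
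\[
2^{2j}\int_0^T\|\Delta_jw_k\|_1dt\lesssim\cE_0+2^{3j}y_j .
\]
On $\Ran B$ we have $G'(e)=B_0+O(\delta)$, and $e^{tB_0}$ decays exponentially. So \eqref{zeq} and \eqref{comm} give
\[
\int_0^T\|\Delta_jz\|_1dt\lesssim2^{-j}\cE_0+2^jy_j .
\]
Applying $\Delta_j$ to \eqref{rec} and using \eqref{comm} again, we find $y_j\lesssim2^{-2j}\cE_0+2^jy_j$. Hence, for a sufficiently negative $j_0$ independent of $\delta$,
\begin{equation}\label{yj}
y_j\lesssim2^{-2j}\cE_0\qquad(j\le j_0).
\end{equation}
For $j_0<j\le J$, \eqref{Veq} and \eqref{comm} give
\[
\|(\partial_t+A\partial_x-B)\Delta_jV\|_1\le C_{j_0}\big(\delta\|\Delta_jV\|_1+\cD\big).
\]
The function on the left has its spectrum in a fixed compact subset of $(0,\infty)$. By Lemma \ref{green}(a), once $\delta$ is small in terms of $j_0$,
\begin{equation}\label{mid}
\sup_{t\le T}\|\Delta_jV\|_1+y_j\le C_{j_0}\cE_0\qquad(j_0<j\le J).
\end{equation}

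\noindent
\underline{Step 4: Summation.} By \eqref{yj} and \eqref{mid},
\[
\int_0^T\big(\|\partial_x^3V\|_1+\|\partial_x^4V\|_1\big)dt\lesssim\sum_{j\le J}2^{3j}y_j\le C_{j_0}\cE_0 .
\]
The $L^1$ estimate for the scalar parabolic equation \eqref{weq} now gives $\|w_k(t)\|_1\le C_{j_0}\cE_0$. Equation \eqref{zeq} gives $\sup_t\|z\|_1\lesssim\cE_0+\sup_t\|V_x\|_1$. Bernstein's inequality for $j\le j_0$, together with \eqref{mid}, gives
\[
\|V_x\|_1+\|V_{xx}\|_1\le C2^{j_0}\|V\|_1+C_{j_0}\cE_0 .
\]
Inserting these bounds in \eqref{rec}, we get $\sup_t\|V\|_1\le C_{j_0}\cE_0+C2^{j_0}\sup_t\|V\|_1$, with $C$ independent of $j_0$. We fix $j_0$ so that \eqref{yj} holds and $C2^{j_0}\le\frac12$, and then we fix $\delta$.
\end{proof}

\subsection{High-frequency analysis}
Here (H4) is not needed. We use the eigenbasis of $A$ normalized as in Appendix \ref{A1}, and $|\cdot|$ is the $\ell^1$ norm.

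\smallskip\noindent
\underline{Step 1: An extended system.} Fix $\Lambda=\diag(\Lambda_i)$ with $\lambda_n<\Lambda_1<\dots<\Lambda_n$. Put
\[
N_{ik}=-\frac{B_{ik}}{\lambda_i-\lambda_k}\ \ (i\ne k),\qquad N_{ii}=0,\qquad\Gamma=AN-N\Lambda .
\]
Then $B+AN-NA=B_d\triangleq\diag(B_{ii})$. If $U$ solves \eqref{sys} and $\Psi=\cK U$, then
\begin{equation}\label{ext0}
\left\{\begin{aligned}
U_t+(F(U)+\Gamma\Psi)_x&=G(U)+\Gamma(I-\cK)U,\\
\Psi_t+\Lambda\Psi_x&=(I-\cK)(\Lambda U-F(U))+\cK G(U).
\end{aligned}\right.
\end{equation}
We now regard $U$ and $\Psi$ as independent, and use the linear coordinates
\[
Z=(W,Y)=(U+N\Psi,\theta\Psi)\in\R^{2n},\qquad\theta>0 .
\]
The flux of \eqref{ext0} becomes $\mathcal F(Z)=(AW+F_2(U),\Lambda Y)$. Its Jacobian at $0$ is diagonal. Its first $n$ fields are those of $F$, and the other $n$ have constant speeds. So it satisfies (H1). When the two states of a Riemann problem have the same $\Psi$, its Lax solution is that of $F$, with $\Psi$ constant.

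Since $B+\Gamma+N(\Lambda-A)=B_d$, the source of \eqref{ext0} becomes
\[
\big(B_dU,\ \theta(\Lambda-A)U\big)+M_0\cK U+R_1(U)+\cK R_2(U),
\]
where $M_0$ is a constant matrix and $R_1,R_2$ vanish to second order at $0$. The first term equals $\cB Z+M_1\Psi$ for a constant matrix $M_1$, where
\[
\cB Z=\big(B_dW,\ \theta(\Lambda-A)W-Y\big).
\]
By \eqref{diagpos}, we can fix $\theta,\nu>0$ so small that, for small $h>0$,
\begin{equation}\label{dom}
|(I+h\cB)Z|\le(1-4\nu h)|Z| .
\end{equation}
Replacing $M_1\Psi$ by $M_1\cK U$, we arrive at the system that we shall solve:
\begin{equation}\label{ext}
Z_t+\mathcal F(Z)_x=\cG(Z)\triangleq\cB Z+\cR(Z),\qquad Z|_{t=0}=Z_0\triangleq(U_0+N\cK U_0,\theta\cK U_0),
\end{equation}
with $\cR(Z)=(M_0+M_1)\cK U+R_1(U)+\cK R_2(U)$. For $L^1$ functions of variation $O(\delta_0)$,
\begin{equation}\label{R}
\begin{aligned}
\TV\cR(Z)&\lesssim\|\cK U_x\|_1+\delta_0\TV Z,\\
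\|\cR(Z)-\cR(\widetilde Z)\|_1&\lesssim\|\cK(U-\widetilde U)\|_1+\delta_0\|Z-\widetilde Z\|_1 .
\end{aligned}
\end{equation}

Any small bounded weak solution $Z\in C([0,T];L^1)$ of \eqref{ext} yields a solution of \eqref{sys}. Indeed, put $E=\Psi-\cK U$. Then \eqref{ext0} holds with extra terms $M_2E$ and $M_3E$ on the right, for constant matrices $M_2,M_3$. Its first line reads $U_t+F(U)_x=G(U)-\Gamma E_x+M_2E$. Applying $\cK$ and subtracting from the second line, we get
\[
E_t+\Lambda E_x=M_3E+\Gamma(I-\cK)E-M_2\cK E,\qquad E|_{t=0}=0 .
\]
The right side is a bounded operator on $L^1$ applied to $E$. Hence $E=0$.

\smallskip\noindent
\underline{Step 2: The source step.} Let $S_t,\Upsilon,\Phi$ be the semigroup and the functionals associated with $\mathcal F$ in Appendix \ref{A1}.

\begin{Lemma}\label{source}
Let $\delta_0$ and $h$ be small. Let $z,\tilde z,r,\tilde r$ be step functions with $\Upsilon(z)+\Upsilon(\tilde z)<\delta_0$ and $\TV r+\TV\tilde r\lesssim\delta_0$. Put $z^*=z+h(\cB z+r)$ and $\tilde z^*=\tilde z+h(\cB\tilde z+\tilde r)$. Then
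\[
\Upsilon(z^*)\le(1-2\nu h)\Upsilon(z)+Ch\TV r,\qquad
\Phi(z^*,\tilde z^*)\le(1-2\nu h)\Phi(z,\tilde z)+Ch\|r-\tilde r\|_1 .
\]
\end{Lemma}
\begin{proof}
Let $\varphi$ be either of the maps $\sigma,q$ of Appendix \ref{A1}, viewed as a function of the first state $z_1$ and the difference $d=z_2-z_1$. It is $C^2$ and vanishes for $d=0$. Hence $|\partial_{z_1}\varphi|\lesssim|d|$ and $|\partial_d\varphi-I|\lesssim\delta_0$. When each $z_i$ is replaced by $z_i+h(\cB z_i+r_i)$ with $|r_i|\lesssim\delta_0$, the new value is therefore
\begin{equation}\label{phi}
\varphi^*=(I+h\cB)\varphi+O(h)\big(\delta_0|\varphi|+|r_2-r_1|\big).
\end{equation}

Apply this to $\sigma$ at every jump of $z$ or $r$. By \eqref{dom},
\[
\mathcal V(z^*)\le(1-4\nu h+C\delta_0h)\mathcal V(z)+Ch\TV r,\qquad\sum|\sigma^*-\sigma|\lesssim h(\mathcal V(z)+\TV r).
\]
Each term of $\mathcal Q$ is $|s||s'|$ or $|s||s'|-s_+s'_+$, where $s,s'$ are wave strengths. So $|\mathcal Q(z^*)-\mathcal Q(z)|\lesssim\delta_0\sum|\sigma^*-\sigma|$. Since $\Upsilon\le(1+C\delta_0)\mathcal V$, the first inequality follows.

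In \eqref{BLY}, the weights $\omega_i^\pm$ are $O(\delta_0)$. By the bounds just proved, they change by $O(h\delta_0)$. Consequently
\[
\Phi(z^*,\tilde z^*)-\Phi(z,\tilde z)\le\int\big(|q^*|-|q|+C\delta_0|q^*-q|+Ch\delta_0|q|\big)\,dx .
\]
We conclude by \eqref{phi} for $q$, by \eqref{dom}, and by $\Phi\le(1+C\delta_0)\int|q|\,dx$.
\end{proof}

\noindent
\underline{Step 3: The approximate solutions.} For $U_0\in L^1$ of small variation, define
\[
Z_p^-=S_hZ_{p-1},\qquad Z_p=Z_p^-+h\cG(Z_p^-)\qquad(p\ge1),
\]
and put $Z^{(h)}(t)=S_{t-ph}Z_p$ on $[ph,(p+1)h)$. Let $U_p^-$ be the $U$-component of $Z_p^-$. Tildes denote the same objects for a second datum, which may be zero.

Say that a pair $(z,\tilde z)$ is \emph{controlled by} $(\alpha,\beta)$ if it is an $L^1$ limit of pairs of step functions $(z_k,\tilde z_k)$ with
\[
\limsup\big(\Upsilon(z_k)+\Upsilon(\tilde z_k)\big)\le\alpha,\qquad\limsup\Phi(z_k,\tilde z_k)\le\beta .
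\]
This implies $\TV z+\TV\tilde z\lesssim\alpha$ and $\|z-\tilde z\|_1\lesssim\beta$. If $\alpha<\delta_0$, then $S_t$ preserves this property, by Lemma \ref{SRS}(c) and a diagonal argument.

For the source step, approximate $\cR(Z_p^-)$ and $\cR(\widetilde Z_p^-)$ in $L^1$ by step functions of no larger variation. Then apply Lemma \ref{source} and \eqref{R}, with $\delta_0$ now fixed so small that the last terms in \eqref{R} are absorbed. By induction, $(Z^{(h)}(t),\widetilde Z^{(h)}(t))$ is controlled by $(\alpha_p+\tilde\alpha_p,\beta_p)$ on $[ph,(p+1)h)$, where
\begin{equation}\label{ab}
\begin{aligned}
\alpha_0&=C\TV U_0,&\alpha_p&=(1-\nu h)\alpha_{p-1}+Ch\|\cK\partial_xU_p^-\|_1,\\
\beta_0&=C\|U_0-\widetilde U_0\|_1,&\beta_p&=(1-\nu h)\beta_{p-1}+Ch\|\cK(U_p^--\widetilde U_p^-)\|_1 .
\end{aligned}
\end{equation}
This holds, and the scheme continues, as long as $\alpha_p,\tilde\alpha_p<\delta_0/2$. In particular,
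\begin{equation}\label{crude}
\alpha_p\le(1+Ch)\alpha_{p-1},\qquad\beta_p\le(1+Ch)\beta_{p-1}.
\end{equation}
We say that $U$ is \emph{generated} on $[0,T]$ by a sequence $h\to0$ if $\alpha_p<\delta_0/2$ for $ph\le T$, and $Z^{(h)}$ converges in $L^1$, uniformly on $[0,T]$, to a function $Z$ with $U$-component $U$. We allow $T=0$.

\begin{Prop}\label{high}
There exist $J,C_1,\rho_0>0$ with the following properties. Let $U$ be generated on $[0,T]$ and let $\gamma\in\{0,\frac12\}$.
\begin{itemize}
\item[\rm(i)] $U$ is an admissible solution in ${\rm Lip}([0,T];L^1)$, and
\[
\sup_{t\le T}\la t\ra^\gamma\TV U(t)\lesssim\TV U_0+\sup_{t\le T}\la t\ra^\gamma\|\partial_xU^\ell(t)\|_1 .
\]
\item[\rm(ii)] If $\widetilde U$ is generated on $[0,T]$ by the same sequence, then
\[
\sup_{t\le T}\|U-\widetilde U\|_1\lesssim\|U_0-\widetilde U_0\|_1+\sup_{t\le T}\|(U-\widetilde U)^\ell\|_1 .
\]
\item[\rm(iii)] If $\la t\ra^\gamma\TV U(t)\le\rho$ on $[0,T]$, with $0<\rho\le\rho_0$, then a subsequence generates an extension of $U$ to $[0,T+1]$, on which $\la t\ra^\gamma\TV U(t)\le C_1\rho$.
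\end{itemize}
\end{Prop}

\begin{proof}
While the scheme is defined, \eqref{crude} with $\widetilde U_0=0$ bounds $Z^{(h)}$ in $L^1$ on bounded time intervals. On such intervals, therefore,
\begin{equation}\label{equi}
\|Z^{(h)}(t)-Z^{(h)}(s)\|_1\le C_{T,U_0}(|t-s|+h).
\end{equation}
Telescoping and Lemma \ref{SRS}(a) give, for any interval $I$ and $I_s=I+[-\hat\lambda s,\hat\lambda s]$,
\begin{equation}\label{tele}
\|Z^{(h)}(\tau+s)-S_sZ^{(h)}(\tau)\|_{L^1(I)}\lesssim h\sum_{\tau<ph\le\tau+s}\|\cG(Z_p^-)\|_{L^1(I_s)} .
\end{equation}

\emph{Proof of} (i) \emph{and} (ii). The function $Z^{(h)}$ solves the conservation law with source $h\sum_p\delta_{t=ph}\cG(Z_p^-)$. So its limit solves \eqref{ext}, and it is Lipschitz in $L^1$ by \eqref{equi}. By Step 1, $U$ solves \eqref{sys} and $\Psi=\cK U$.

Let $Z^\sharp$ be the Lax solution for any two states $Z^\pm$ of size $O(\delta_0)$. Since $\cG(Z_p^-)$ is bounded in $L^\infty$, \eqref{tele} and Lemma \ref{SRS}(a) imply, for $R\ge\hat\lambda$,
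\begin{equation}\label{riem}
\int_{|x|\le Rs}|Z(\tau+s,y+x)-Z^\sharp(x/s)|\,dx\lesssim\int_{|x|\le2Rs}|Z(\tau,y+x)-Z^{{\rm sgn}\,x}|\,dx+Rs^2 .
\end{equation}
Take $Z^\pm=Z(\tau,y\pm)$. The right side is then $o(s)$. As $\Psi$ is continuous, the $U$-component of $Z^\sharp$ is $U^\sharp$. This proves \eqref{adm}.

The operator $\cK\partial_x$ is bounded on $L^1$, so we can pass to the limit in \eqref{ab}. As $ph\to t$,
\begin{equation}\label{alim}
\TV U(t)\lesssim\lim\alpha_p=Ce^{-\nu t}\TV U_0+C\int_0^te^{-\nu(t-s)}\|\cK U_x(s)\|_1\,ds .
\end{equation}
In the same way,
\[
\|(U-\widetilde U)(t)\|_1\lesssim e^{-\nu t}\|U_0-\widetilde U_0\|_1+\int_0^te^{-\nu(t-s)}\|\cK(U-\widetilde U)(s)\|_1\,ds .
\]
These constants do not depend on $J$. Insert \eqref{split} and take the weighted suprema. We fix $J$ so large that the terms with the factor $2^{-J}$ are absorbed. This gives (i) and (ii).

\emph{Proof of} (iii). By \eqref{alim}, for small $h$ we have $\alpha_p\lesssim\rho\la ph\ra^{-\gamma}$ up to time $T$. By \eqref{crude}, the same bound holds up to time $T+1$, with a larger constant independent of $T$. For small $\rho_0$, it keeps $\alpha_p$ below $\delta_0/2$.

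To extract a limit, we must control the tails. Put
\[
\omega(t)=\lim_{R\to\infty}\limsup_{h\to0}\sup_{s\le t}\|Z^{(h)}(s)\|_{L^1(|x|>R)} .
\]
We have $\|\cG(z)\|_{L^1(|x|>2R)}\lesssim\|z\|_{L^1(|x|>R)}+e^{-R}\|z\|_1$. So \eqref{tele} gives $\omega(\tau+s)\le C\omega(\tau)+Cs\,\omega(\tau+s)$. Since $\omega$ is finite and $\omega(0)=0$, it vanishes identically. Helly's theorem and \eqref{equi} now provide the required subsequence.
\end{proof}

\subsection{Proof of global existence and uniqueness}\label{s33}
\noindent\textbf{\emph{Proof of Theorem \ref{T1}.}}

\noindent\underline{Step 1: Integrable data.} Let $0\neq U_0\in L^1$. By Propositions \ref{low} and \ref{high}(i), there is $C_*\ge1$ such that every generated solution of small enough variation satisfies $\TV U(t)\le C_*\cE_0$. Suppose that $U$ is generated on $[0,T]$ and obeys this bound, as is the case for $T=0$. Proposition \ref{high}(iii), with $\gamma=0$, extends it to $[0,T+1]$ with variation at most $C_1C_*c_0$. If $c_0$ is small, the bound $C_*\cE_0$ therefore holds on $[0,T+1]$. Induction and a diagonal extraction give a global solution. With \eqref{energy}, this proves \eqref{main}.

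\smallskip\noindent
\underline{Step 2: General data.} The truncations $\mathbf 1_{[-k,k]}U_0$ are integrable and do not increase $\cE_0$. The corresponding solutions are bounded in $BV$ and equi-Lipschitz in $L^1_{\rm loc}$. A subsequence converges in $L^1_{\rm loc}$, locally uniformly in time, and so do its images under $\cK$. The weak formulation, \eqref{main} and \eqref{riem} pass to the limit, and \eqref{riem} implies \eqref{adm}.

\smallskip\noindent
\underline{Step 3: Uniqueness.} This step does not use (H4). It adapts the Lebesgue point argument of Bressan and De Lellis \cite{BD}. Let $U\in{\rm Lip}([0,T];L^1)$ be admissible with small variation, and let $S^F$ be the semigroup of the flux $F$. We claim that, at each Lebesgue point $\tau$ of $t\mapsto\TV U(t)$,
\begin{equation}\label{tang}
\|U(\tau+s)-S^F_sU(\tau)-sG(U(\tau))\|_1=o(s)\qquad(s\downarrow0).
\end{equation}

Given $\kappa>0$, choose $-\infty=y_0<y_1<\dots<y_{k+1}=\infty$ such that $U(\tau)$ has variation at most $\kappa$ on each open interval $(y_i,y_{i+1})$. Put
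\[
I_i(s)=(y_i+\hat\lambda s,\ y_{i+1}-\hat\lambda s),\qquad v_i(s)=\TV(U(\tau+s);I_i(s)).
\]
By lower semicontinuity, $\liminf_{s\downarrow0}v_i(s)\ge v_i(0)$. By \eqref{adm}, the variation of $U(\tau+s)$ on $|x-y_i|\le\hat\lambda s$ has lower limit at least $|U(\tau,y_i+)-U(\tau,y_i-)|$. These lower bounds add up to $\TV U(\tau)$. Hence
\[
v_i(s)\le v_i(0)+|\TV U(\tau+s)-\TV U(\tau)|+o(1).
\]

Let $A_i=F'(U(\tau,x_i))$ for some $x_i\in I_i(0)$, and write $U_t+A_iU_x=G(U)+(A_iU-F(U))_x$. At time $\tau+s$, the last term has mass $\lesssim(v_i(s)+v_i(0)+o(1))v_i(s)$ on $I_i(s)$. Since $\tau$ is a Lebesgue point, Duhamel's formula yields
\[
\|U(\tau+s)-e^{-sA_i\partial_x}U(\tau)-sG(U(\tau))\|_{L^1(I_i(s))}\le Csv_i(0)^2+o(s).
\]
By Lemma \ref{SRS}(b), $S^F_sU(\tau)$ satisfies the same estimate without the term $G$. On $|x-y_i|\le\hat\lambda s$, both $U(\tau+s)$ and $S^F_sU(\tau)$ are within $o(s)$ of the same Lax solution in $L^1$. So the left side of \eqref{tang} is at most $C\kappa s+o(s)$, which proves the claim.

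Let $\mathcal P_t$ be the local process of Lemma \ref{proc}, and let $0<t-t_0\le T_0$. The map $\tau\mapsto\mathcal P_{t-\tau}U(\tau)$ is Lipschitz on $[t_0,t]$. By \eqref{tang}, its right derivative vanishes almost everywhere. Thus $U(t)=\mathcal P_{t-t_0}U(t_0)$, and uniqueness follows.\qed

\section{Uniform time asymptotics}\label{s4}
We now prove Theorem \ref{T2}, assuming only (H1)--(H3).

\subsection{Time-decay of the solution}
Let $U$ be generated on $[0,T]$, and set $X(T)=\sup_{t\le T}\big(\|U\|_1+\la t\ra^{1/2}\TV U\big)$. With the kernel $\mathsf G$ of Lemma \ref{green}, and since $G_2=QG_2$,
\begin{equation}\label{duh}
U^\ell(t)=\mathsf G(t)*U_0+\int_0^t\Big(\mathsf G(t-s)Q*G_2(U(s))-\partial_x\mathsf G(t-s)*F_2(U(s))\Big)ds .
\end{equation}
Because $\|U\|_\infty\lesssim\TV U$, we have
\[
\|(F_2,G_2)(U(s))\|_1\lesssim X^2\la s\ra^{-1/2},\qquad\TV(F_2,G_2)(U(s))\lesssim X^2\la s\ra^{-1}.
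\]
Lemma \ref{green}(b) gives
\[
\|U^\ell(t)\|_1\lesssim\cX_0+X^2\int_0^t\la t-s\ra^{-1/2}\la s\ra^{-1/2}ds\lesssim\cX_0+X^2 .
\]
To estimate $\partial_xU^\ell$, put the derivative on the kernel for $s<t/2$ and on the nonlinearity for $s>t/2$:
\[
\|\partial_xU^\ell(t)\|_1\lesssim\frac{\cX_0}{\la t\ra^{1/2}}+X^2\int_0^{t/2}\frac{ds}{\la t-s\ra\la s\ra^{1/2}}+X^2\int_{t/2}^t\frac{ds}{\la t-s\ra^{1/2}\la s\ra}\lesssim\frac{\cX_0+X^2}{\la t\ra^{1/2}} .
\]
By Proposition \ref{high}(i) with $\gamma=\frac12$, and by \eqref{split}, there is $C_*\ge1$ such that
\begin{equation}\label{boot}
X(T)\le C_*\big(\cX_0+X(T)^2\big).
\end{equation}

Suppose that $X(T)\le2C_*\cX_0$, which is true for $T=0$. Extend $U$ by Proposition \ref{high}(iii). Since $\|U_t\|_1\lesssim\TV U+\|U\|_1$, Gronwall's inequality on $[T,T+1]$ gives $X(T+1)\le C_2\cX_0$, with $C_2$ independent of $T$. If $C_2^2c_1\le1$, then \eqref{boot} improves this to $X(T+1)\le2C_*\cX_0$. By induction, the solution is global and satisfies the first two bounds in \eqref{decay}. It is unique by Step 3 of Section \ref{s33}.

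Finally, $(QU)_t=B_0QU+G_2(U)-QF(U)_x$, and the last two terms have mass $O(\cX_0\la t\ra^{-1/2})$. As $e^{tB_0}$ decays exponentially,
\[
\|G(U)\|_1\lesssim\|QU\|_1+\|G_2(U)\|_1\lesssim\cX_0\la t\ra^{-1/2}.
\]

\subsection{Uniform estimate of the difference}
The construction can start from any sequence $h\to0$. So we may assume that $U$ and $\widetilde U$ are generated by the same sequence. Put $d(T)=\sup_{t\le T}\|U-\widetilde U\|_1$. By \eqref{decay},
\[
\|(F_2,G_2)(U(s))-(F_2,G_2)(\widetilde U(s))\|_1\lesssim c_1\la s\ra^{-1/2}d(T).
\]
Subtracting the two formulas \eqref{duh}, we get $\|(U-\widetilde U)^\ell(t)\|_1\lesssim\|U_0-\widetilde U_0\|_1+c_1d(T)$. Proposition \ref{high}(ii) then gives $d(T)\lesssim\|U_0-\widetilde U_0\|_1+c_1d(T)$. For small $c_1$ this is \eqref{lip}, and Theorem \ref{T2} is proved.\qed

\appendix
\section{Appendix}
\subsection{Some tools for conservation laws}\label{A1}
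Let $z_t+f(z)_x=0$ satisfy (H1). Parametrize the wave curves by the characteristic speed in the genuinely nonlinear fields, and by arc length in the others. Use coordinates in which their tangents at the origin are the coordinate vectors.

Let $\sigma(z_1,z_2)$ be the vector of wave strengths in the Lax solution joining $z_1$ to $z_2$. Let $q(z_1,z_2)$ be the analogous vector when only Hugoniot curves are used. Both maps are $C^2$, vanish on the diagonal, and have $z_2$-derivative $I$ at the origin.

A \emph{step function} is piecewise constant, with finitely many jumps and compact support. For such $z$, let $\mathcal V(z)$ be the sum of $|\sigma|$ over its jumps. Let $\mathcal Q(z)$ be the sum of $|s||s'|$ over all pairs of approaching waves, with strengths $s,s'$. Two waves approach if the left one belongs to a faster family, or if they belong to the same genuinely nonlinear family and one of the strengths is negative. The Glimm functional is $\Upsilon=\mathcal V+\kappa_0\mathcal Q$.

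With $q=q(z(x),\tilde z(x))$, the Bressan--Liu--Yang functional \cite{BLY} has the form
\begin{equation}\label{BLY}
\Phi(z,\tilde z)=\sum_i\int\big(|q_i|+\omega_i^+(q_i)_++\omega_i^-(q_i)_-\big)dx,\qquad
\omega_i^\pm=\kappa_1\mathcal A_i^\pm+\kappa_2\big(\mathcal Q(z)+\mathcal Q(\tilde z)\big).
\end{equation}
Here $\mathcal A_i^\pm(x)$ is the total strength of certain waves of $z$ and $\tilde z$. Whether a wave is counted depends only on $i$, the sign $\pm$, its family, the function it belongs to, and the side of $x$ on which it lies. For small variations, $\Upsilon\sim\TV z$ and $\Phi\sim\|z-\tilde z\|_1$.

\begin{Lemma}[{\cite[Chapters 7--9]{Bre}, \cite{BLY,CG2}}]\label{SRS}
For suitable constants $\kappa_i$, there is a semigroup $S_t$ of weak solutions, on an $L^1$-closed domain containing all $L^1$ functions of small variation, with the following properties. Here $\hat\lambda$ is a constant exceeding all wave speeds in absolute value.
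\begin{itemize}
\item[\rm(a)] One has $\|S_tz-S_sz\|_1\lesssim|t-s|$ and, for every interval $I$,
\[
\|S_tz-S_t\tilde z\|_{L^1(I)}\lesssim\|z-\tilde z\|_{L^1(I+[-\hat\lambda t,\hat\lambda t])}.
\]
If $z$ is a step function, then $S_tz$ consists of the Lax solutions at its jumps, until these meet.
\item[\rm(b)] For $a<x_0<b$,
\[
\|S_sz-e^{-sf'(z(x_0))\partial_x}z\|_{L^1(a+\hat\lambda s,\,b-\hat\lambda s)}\lesssim s\,\TV(z;(a,b))^2 .
\]
\item[\rm(c)] Let $z,\tilde z$ be step functions of small variation and let $t>0$. Front tracking provides step functions $z_k\to S_tz$ and $\tilde z_k\to S_t\tilde z$ in $L^1$ such that
\[
\limsup\Upsilon(z_k)\le\Upsilon(z),\quad\limsup\Upsilon(\tilde z_k)\le\Upsilon(\tilde z),\quad\limsup\Phi(z_k,\tilde z_k)\le\Phi(z,\tilde z).
\]
\end{itemize}
\end{Lemma}

\begin{Lemma}[\cite{CG1}]\label{proc}
Under {\rm(H1)}, there are $T_0>0$ and a local semigroup $(\mathcal P_t)_{0\le t\le T_0}$ for \eqref{sys}, whose domains contain all $L^1$ functions of small variation. The map $(t,u)\mapsto\mathcal P_tu$ is Lipschitz in $L^1$ on bounded sets, and $\|\mathcal P_su-S^F_su-sG(u)\|_1=o(s)$ as $s\downarrow0$.
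\end{Lemma}

\subsection{Linear estimates}
The first lemma is the reason for using one-sided dyadic blocks. It is elementary, and we claim no novelty for it.

\begin{Lemma}\label{heat}
Let $b>0$ be constant, and let $a(t,x)$ be real, bounded and Lipschitz in $x$. Suppose that $W\in{\rm Lip}([0,T];L^1)$ has its spectrum in $[\lambda,4\lambda]$, with $\lambda>0$, and solves $W_t+(aW)_x-bW_{xx}=f$. Then
\[
\|W(t)\|_1+b\lambda^2\int_0^t\|W\|_1ds\le\|W(0)\|_1+\int_0^t\|f\|_1ds .
\]
\end{Lemma}
\begin{proof}
The function $g=e^{-i\lambda x}W$ has nonnegative frequencies, so $ig_x=-|\partial_x|g$. Hence
\[
g_t+(ag)_x+i\lambda ag+b\lambda^2g=b(\partial_x^2-2\lambda|\partial_x|)g+e^{-i\lambda x}f .
\]
Multiply by $\bar g/|g|$, take real parts and integrate. The terms containing $a$ contribute nothing. The first term on the right contributes a nonpositive amount, because the heat and Poisson semigroups contract $L^1$.
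\end{proof}

The last two lemmas are classical in substance; compare \cite{SK,BHN}. Let $a_k$ be the distinct eigenvalues of $PA$ on $\Ker B$, and let $\Pi_k$ be the orthogonal projections onto the corresponding eigenspaces.

\begin{Lemma}\label{spec}
For small $e\in\mathcal M$ and $\zeta\in\mathbb C$, there is a smooth matrix $\mathsf T(e,\zeta)$, analytic in $\zeta$ and real for real $\zeta$, with $\mathsf T(0,0)=I$ and
\[
\mathsf T^{-1}\big(G'(e)-\zeta F'(e)\big)\mathsf T=\sum_k\zeta\,\mathsf M_k(e,\zeta)\Pi_k+\mathsf B(e,\zeta)Q .
\]
Here $\mathsf B$ acts on $\Ran B$, with $\mathsf B(0,0)=B_0$, and $\mathsf M_k$ acts on $\Ran\Pi_k$. Moreover $\mathsf M_k(0,\zeta)=-a_kI+\zeta b_k+O(\zeta^2)$, where $\la b_kw,w\ra\ge c|w|^2$ on $\Ran\Pi_k$.
\end{Lemma}
\begin{proof}
The spectral projections separate the $m$ eigenvalues near $0$ from the others, smoothly in $(e,\zeta)$. Since $G'(e)$ has an $m$-dimensional kernel, the first block vanishes for $\zeta=0$, and can be divided by $\zeta$.

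For $e=0$, its invariant subspace is the graph of $\zeta B_0^{-1}QA+O(\zeta^2)$ over $\Ker B$. So the quotient is $-PA-\zeta PAB_0^{-1}QA+O(\zeta^2)$. Split it again along the eigenvalues $a_k$. This changes the first-order term by a commutator with $PA$, whose diagonal blocks vanish. Thus $b_k=-\Pi_kAB_0^{-1}QA\Pi_k$, and $\la b_kw,w\ra\ge c|QAw|^2$. If $w\in\Ran\Pi_k$ and $QAw=0$, then $Aw=a_kw$ and $w\in\Ker B$, so $w=0$ by (H3).
\end{proof}

\begin{Lemma}\label{green}
{\rm(a)} If $\vartheta\in C_c^\infty(\R\setminus\{0\})$, the kernel with symbol $\vartheta(\xi)e^{t(B-i\xi A)}$ has $L^1$ norm $O(e^{-ct})$.

{\rm(b)} The kernel $\mathsf G(t)$ with symbol $\chi(2^{-J}\xi)e^{t(B-i\xi A)}$ satisfies, for $j=0,1,2$,
\[
\|\partial_x^j\mathsf G(t)\|_1\lesssim\la t\ra^{-j/2},\qquad\|\partial_x^j\mathsf G(t)Q\|_1\lesssim\la t\ra^{-(j+1)/2}.
\]
\end{Lemma}
\begin{proof}
We use the inequality $\|g\|_1\lesssim\|\hat g\|_2^{1/2}\|\partial_\xi\hat g\|_2^{1/2}$.

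(a) Let $\xi\ne0$, and suppose that $(B-i\xi A)w=\mu w$ with ${\rm Re}\,\mu\ge0$. Taking the scalar product with $w$ gives $Bw=0$. Then $w=0$ by (H3). By compactness, the symbol and its derivative decay exponentially on the support of $\vartheta$.

(b) By (a), we may restrict to small $\xi$ and apply Lemma \ref{spec} with $e=0$ and $\zeta=i\xi$. The block $\mathsf B$ decays exponentially. In the $k$-th block, remove the factor $e^{-ia_k\xi t}$, which is a translation. What remains of the symbol of $\partial_x^j\mathsf G$ is a cutoff times
\[
(i\xi)^j\,\mathsf T\,e^{-t\xi^2(b_k+O(\xi))}\,\Pi_k\mathsf T^{-1}.
\]
This is $O(|\xi|^je^{-ct\xi^2})$. Its $L^2$ norm is $O(\la t\ra^{-j/2-1/4})$, and that of its derivative is $O(\la t\ra^{-j/2+1/4})$. This gives the first bound. The second follows in the same way, because $\Pi_k\mathsf T^{-1}Q=O(\xi)$.
\end{proof}

\begin{thebibliography}{99}\small
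\bibitem{AG} D. Amadori, G. Guerra, Uniqueness and continuous dependence for systems of balance laws with dissipation, Nonlinear Anal. 49 (2002).
\bibitem{Bia} S. Bianchini, Hyperbolic limit of the Jin--Xin relaxation model, Comm. Pure Appl. Math. 59 (2006).
\bibitem{BHN} S. Bianchini, B. Hanouzet, R. Natalini, Asymptotic behavior of smooth solutions for partially dissipative hyperbolic systems with a convex entropy, Comm. Pure Appl. Math. 60 (2007).
\bibitem{Bre} A. Bressan, Hyperbolic Systems of Conservation Laws. The One-Dimensional Cauchy Problem, Oxford University Press, 2000.
\bibitem{BD} A. Bressan, C. De Lellis, A remark on the uniqueness of solutions to hyperbolic conservation laws, Arch. Ration. Mech. Anal. 247 (2023).
\bibitem{BLY} A. Bressan, T.-P. Liu, T. Yang, $L^1$ stability estimates for $n\times n$ conservation laws, Arch. Ration. Mech. Anal. 149 (1999).
\bibitem{CZ} G. Chen, Y. Zeng, BV solutions to a hyperbolic system of balance laws with logistic growth, arXiv preprint (2023).
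\bibitem{CLL} G.-Q. Chen, C. D. Levermore, T.-P. Liu, Hyperbolic conservation laws with stiff relaxation terms and entropy, Comm. Pure Appl. Math. 47 (1994).
\bibitem{Chr} C. Christoforou, Hyperbolic systems of balance laws via vanishing viscosity, J. Differential Equations 221 (2006).
\bibitem{CG1} R. M. Colombo, G. Guerra, Hyperbolic balance laws with a non local source, Comm. Partial Differential Equations 32 (2007).
\bibitem{CG2} R. M. Colombo, G. Guerra, On the stability functional for conservation laws, Nonlinear Anal. 69 (2008).
\bibitem{CET} P. Constantin, W. E, E. S. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, Comm. Math. Phys. 165 (1994).
\bibitem{CD} T. Crin-Barat, R. Danchin, Partially dissipative one-dimensional hyperbolic systems in the critical regularity setting, and applications, Pure Appl. Anal. 4 (2022).
\bibitem{CSZ} T. Crin-Barat, L.-Y. Shou, J. Zhang, Strong relaxation limit and uniform time asymptotics of the Jin-Xin model in the $L^p$ framework, arXiv preprint (2023).
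\bibitem{D95} C. M. Dafermos, A system of hyperbolic conservation laws with frictional damping, Z. Angew. Math. Phys. 46 (1995).
\bibitem{D13} C. M. Dafermos, Hyperbolic systems of balance laws with weak dissipation II, J. Hyperbolic Differ. Equ. 10 (2013).
\bibitem{D15} C. M. Dafermos, Asymptotic behavior of BV solutions to hyperbolic systems of balance laws with relaxation, J. Hyperbolic Differ. Equ. 12 (2015).
\bibitem{Dbook} C. M. Dafermos, Hyperbolic Conservation Laws in Continuum Physics, 4th ed., Springer, 2016.
\bibitem{DH} C. M. Dafermos, L. Hsiao, Hyperbolic systems of balance laws with inhomogeneity and dissipation, Indiana Univ. Math. J. 31 (1982).
\bibitem{DP} C. M. Dafermos, R. Pan, Global BV solutions for the $p$-system with frictional damping, SIAM J. Math. Anal. 41 (2009).
\bibitem{HN} B. Hanouzet, R. Natalini, Global existence of smooth solutions for partially dissipative hyperbolic systems with a convex entropy, Arch. Ration. Mech. Anal. 169 (2003).
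\bibitem{Liu} T.-P. Liu, Hyperbolic conservation laws with relaxation, Comm. Math. Phys. 108 (1987).
\bibitem{RS} T. Ruggeri, D. Serre, Stability of constant equilibrium state for dissipative balance laws system with a convex entropy, Quart. Appl. Math. 62 (2004).
\bibitem{SK} Y. Shizuta, S. Kawashima, Systems of equations of hyperbolic-parabolic type with applications to the discrete Boltzmann equation, Hokkaido Math. J. 14 (1985).
\bibitem{XK} J. Xu, S. Kawashima, Global classical solutions for partially dissipative hyperbolic system of balance laws, Arch. Ration. Mech. Anal. 211 (2014).
\bibitem{Yong} W.-A. Yong, Entropy and global existence for hyperbolic balance laws, Arch. Ration. Mech. Anal. 172 (2004).
\end{thebibliography}
\end{document}
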